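\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\S{\mathbb{S}}
\def\T{\mathbb{T}}
\def\V{\mathbb{V}}
\def\cH{\mathcal{H}}
\def\cT{\mathcal{T}}
\def\cX{\mathcal{X}}
\def\eps{\varepsilon}

\title{Harmonic self-maps of spheres and segregation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every map from the round sphere $\S^n$ to itself is homotopic to a smooth harmonic map, in every dimension $n$. R.~T.~Smith obtained this in 1975 for $n\le 7$. Our maps minimize the energy under a group of symmetries with large weights, and their smoothness comes from the segregation of the components of an auxiliary competitive system. The same method gives a harmonic map in every class of $\pi_m(\S^n)$ when $n\ge7$ and $m\le n+5$.
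\end{abstract}

\section{Introduction}

Consider the system for maps between unit spheres
\begin{equation}\label{eq:hm}
-\Delta u=|du|^2u,\qquad u:\S^m\to\S^n\subset\R^{n+1},
\end{equation}
which is the Euler--Lagrange system of the energy $E(u):=\int_{\S^m}|du|^2$. A \emph{harmonic map} is a smooth solution of \eqref{eq:hm}. For $m\geq3$ the infimum of $E$ over any homotopy class is zero, and it is an old problem to decide whether every class nevertheless contains a harmonic map, see \cite{EL} and \cite[Problem 112]{Ya}. In the basic case $m=n$ the classes are labelled by the degree, and Smith \cite{Sm} gave a positive answer for $n\le7$. We settle this case in all dimensions.

\begin{theorem}\label{thm:degree}
For every $n\ge1$ and every $k\in\Z$ there is a harmonic map $\S^n\to\S^n$ of degree $k$. If $n\geq3$ there are infinitely many, no two of which differ by isometries of the domain and the target.
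\end{theorem}

The maps have the following symmetries. Let $n\ge3$ and write $\R^{n+1}=\R^d\times(\C^2)^\ell$ with $0\le d\le3$ and $\ell\ge1$. Set $k_1:=k$ and $k_j:=1$ for $j\geq2$. Given a large integer $K$, put
\begin{equation}\label{eq:weights}
a_j:=K,\quad b_j:=K+k_j,\quad q_j:=4a_j-1,\quad p_j:=4b_j-1,\qquad\text{so that}\quad a_jp_j-b_jq_j=k_j.
\end{equation}
The group $T_j:=\{(\zeta,\omega)\in\S^1\times\S^1:\zeta^{q_j}=\omega^{p_j}\}$ acts on the $j$-th copy of $\C^2$ by
\begin{equation}\label{eq:actions}
(z,w)\mapsto(\zeta z,\,\omega w)\ \text{ in the domain},\qquad
(\alpha,\beta)\mapsto(\zeta^{q_j}\alpha,\,\zeta^{a_j}\omega^{-b_j}\beta)\ \text{ in the target}.
\end{equation}
The group $O(d)$ acts on $\R^d$ in the usual way on both sides. Let $\Gamma:=O(d)\times T_1\times\cdots\times T_\ell$.

\begin{theorem}\label{thm:main}
If $K$ is large enough, then $E$ attains its minimum among the $\Gamma$-equivariant maps in $H^1(\S^n,\S^n)$, and every minimizer is smooth and harmonic. One of them, $u_K$, has degree $k$, and $\max|du_K|\to\infty$ as $K\to\infty$.
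\end{theorem}

Adding Hopf maps to the construction, we also reach the next stable stems.

\begin{theorem}\label{thm:stems}
If $n\ge7$ and $m\le n+5$, then every continuous map $\S^m\to\S^n$ is homotopic to a harmonic map.
\end{theorem}

Smith's maps are joins of two \emph{eigenmaps}, that is, of maps between spheres whose components are spherical harmonics of one and the same degree. For them \eqref{eq:hm} becomes an ODE. Ding \cite{Di} and Pettinati and Ratto \cite{PR} determined exactly when this ODE can be solved. For the join of $z\mapsto z^k$, $|k|\geq2$, with an identity map, it has no solution when $n\geq8$. Other dimensions and degrees were reached with eigenmaps coming from isoparametric polynomials, see \cite{ER,PT}. Infinite families of harmonic self-maps in low dimensions were found in \cite{BC,Si}. The min-max theory of \cite{KS} yields harmonic maps in higher dimensions, but does not prescribe their homotopy class.

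The closest earlier work is that of Gastel \cite{Ga}, who minimized the energy among torus equivariant maps. He represented infinitely many elements of each group $\pi_n(\S^n)$, the nontrivial element of $\pi_{n+1}(\S^n)$ for $n\ge3$, and that of $\pi_{n+2}(\S^n)$ for odd $n\geq5$. Theorem \ref{thm:stems} overlaps with these results, and for $m>n$ its proof uses symmetries of the same kind. To our knowledge, Theorem \ref{thm:degree} is the first result that covers all degrees in all dimensions.

Large weights help to rule out singularities, but for a join of maps of circles they force a large degree. The actions \eqref{eq:actions} have large weights and a prescribed degree. Equivariant maps of this type are familiar in the theory of transformation groups \cite{MP}. The difficulty is that the components of a minimizer no longer have a known phase, so one cannot argue directly that its image lies locally in a hemisphere.

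Following the work of Clapp, Fern\'andez and Salda\~na \cite{CFS} on critical polyharmonic systems, we impose symmetries on the sphere under which least energy solutions exist. To overcome the difficulty, we let a parameter in a competitive system diverge, so that its components separate, as they also do in that work. For the Yamabe equation, Clapp, Salda\~na and Szulkin \cite{CSS} added up the separated components to solve a single equation. Our system has three components for each factor $\C^2$. As $K\to\infty$ two of them are kept apart by the third, up to an exponentially small error, and so they can be added up to form the single coordinate $\alpha$. This forces the energy density of any equivariant minimizer to be exponentially close to that of the system. The latter cannot concentrate as it would at a singular point, because the components of the system are nonnegative. The decay estimate is of Agmon's type \cite{Ag}. The use of a positive component, and of Hardy's inequality, to exclude singularities goes back to \cite{HKW,SU}.

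We do not solve the problem for arbitrary $m$ and $n$. In particular, we obtain nothing on $\pi_3(\S^2)$.

Section \ref{sec:symmetry} describes the symmetric setting and identifies the homotopy classes. Section \ref{sec:system} is devoted to the competitive system. In Section \ref{sec:segregation} we show that its components segregate, and prove the three theorems. A degree formula and a numerical bound are left to the Appendix.

\section{Homotopy classes and stationarity by symmetry}\label{sec:symmetry}

We work in a setting that covers all three theorems. Fix integers $0\le s\le s'$ and $\ell\ge0$ with $s'-s+\ell\ge1$, and the following data.
\begin{itemize}
\item For $1\le i\le s$, integers $d_i,g_i\ge1$, with $g_i=1$ if $d_i=1$. We call the pairs $(d_i,g_i)$ the \emph{slow blocks}.
\item For $s<i\le s'$, an integer $\kappa_i$. We set $d_i:=2$ and $g_i:=K+\kappa_i$.
\item For $1\le j\le\ell$, an integer $k_j$. We define $a_j,b_j,p_j,q_j$ and $T_j$ as in the introduction.
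\end{itemize}
Throughout, $K$ is a large integer, and $C,c$ are positive constants independent of $K$. We write
\[
\R^{m+1}=\R^{d_1}\times\cdots\times\R^{d_{s'}}\times(\C^2)^\ell\ \ni\ x=(y_1,\ldots,y_{s'},z_1,w_1,\ldots,z_\ell,w_\ell),
\]
and assume that $m\ge3$. The functions $|y_i|,|z_j|,|w_j|$ are called the \emph{radii}. Integrals are taken over $\S^m$ unless otherwise indicated.

Let $\cH_i$ be the space of spherical harmonics of degree $g_i$ on $\S^{d_i-1}$, with its orthogonal action of $O(d_i)$. It has no nonzero fixed vector. The stabilizer of a point $e\in\S^{d_i-1}$ fixes exactly one line in $\cH_i$, spanned by the unit zonal harmonic $\Phi_i(e)$ with pole $e$. The map $\Phi_i$ is equivariant, its components span $\cH_i$, and
\[
|d\Phi_i|^2=\lambda_i:=g_i(g_i+d_i-2).
\]
If $g_i=1$, then $\cH_i=\R^{d_i}$ and $\Phi_i$ is the identity. We also write $\Phi_i$ for the map $x\mapsto\Phi_i(y_i/|y_i|)$. Set
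\[
\Gamma:=\prod_{i}O(d_i)\times\prod_jT_j,\qquad \V:=\cH_1\times\cdots\times\cH_{s'}\times(\C^2)^\ell,
\]
where $T_j$ acts on $\R^{m+1}$ and on $\V$ by \eqref{eq:actions}. The dimension of $\V$ does not depend on $K$.

Let $\cX$ be the vector space of bounded $\Gamma$-equivariant maps
\[
v=(v_1,\ldots,v_{s'},\alpha_1,\beta_1,\ldots,\alpha_\ell,\beta_\ell)\in H^1(\S^m,\V).
\]
A \emph{least energy map} is a minimizer of $E$ on $\{v\in\cX:|v|=1\text{ a.e.}\}$. This set is weakly closed, so least energy maps exist as soon as it is nonempty.

If $v\in\cX$, then $v_i(x)$ is fixed by the stabilizer of $y_i$. Hence $v_i$ is a scalar function times $\Phi_i$, and
\begin{equation}\label{eq:block}
|dv_i|^2=|\nabla|v_i||^2+\frac{\lambda_i}{|y_i|^2}|v_i|^2\quad\text{a.e.}
\end{equation}
If $d_i=1$, then $v_i$ is odd in $y_i$, so it has zero trace on $\{y_i=0\}$. Recall also that a bounded function with finite Dirichlet integral in the complement of finitely many subspheres of codimension at least two belongs to $H^1(\S^m)$. It follows that replacing $v_i$ by $|v_i|\Phi_i$ gives a map in $\cX$ with the same length and the same energy. Thus a least energy map can always be chosen so that
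\begin{equation}\label{eq:positive}
u_i=|u_i|\Phi_i\qquad\text{for }i=1,\ldots,s'.
\end{equation}

A weak $H^1$ solution of \eqref{eq:hm} is \emph{stationary} if $\frac{d}{dt}\big|_{t=0}E(u\circ\varphi_t)=0$ for the flow $\varphi_t$ of every smooth vector field on $\S^m$.

\begin{lemma}\label{lem:stationary}
Every least energy map $u$ is a stationary weak solution of \eqref{eq:hm}.
\end{lemma}

\begin{proof}
The linear functional $\psi\mapsto\int(\langle du,d\psi\rangle-|du|^2\langle u,\psi\rangle)$ on $C^\infty(\S^m,\V)$ is $\Gamma$-invariant. So its value does not change if $\psi$ is replaced by its $\Gamma$-average, which is equivariant. For equivariant $\psi$ it vanishes, because $(u+t\psi)/|u+t\psi|$ is a competitor for small $t$.

Likewise, the derivative of $E(u\circ\varphi_t)$ at $t=0$ is a $\Gamma$-invariant linear functional of the vector field, continuous in the $C^1$ norm. It vanishes on $\Gamma$-invariant fields, since for them $u\circ\varphi_t$ is a competitor. By averaging, it vanishes on all fields.
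\end{proof}

We shall use the small energy regularity theorem of Evans \cite{Ev} and Bethuel \cite{Be}; see also \cite{LW}.

\begin{theorem}\label{thm:eps}
Let $M$ and $N$ be closed Riemannian manifolds with $\dim M=m\geq3$. There are $\eps_0,r_0>0$, depending only on $M$ and $N$, with the following property. If $u\in H^1(M,N)$ is stationary and weakly harmonic, and $r^{2-m}\int_{B_r(x)}|du|^2\le\eps_0$ for some $r\le r_0$, then $u$ is smooth near $x$.
\end{theorem}

Now let $\phi_i:\S^{d_i-1}\to\S^{e_i-1}$ be eigenmaps with components in $\cH_i$, and let $n+1:=\sum_ie_i+4\ell$. Their join with the identity of $(\C^2)^\ell$ is the map
\[
J:\S^m\to\S^n,\qquad J(x):=\Big(\big(|y_i|\,\phi_i(y_i/|y_i|)\big)_i,\ (z_j,w_j)_j\Big).
\]

\begin{proposition}\label{prop:class}
Assume that there is a smooth least energy map $u$ satisfying \eqref{eq:positive}. Then the class $k_1\cdots k_\ell\,[J]\in\pi_m(\S^n)$ contains a harmonic map $u^\phi$ with $\max|du^\phi|\ge K/2$. If $\phi_i=\Phi_i$ for all $i$, then $u^\phi=u$.
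\end{proposition}

\begin{proof}
There are linear maps $A_i:\cH_i\to\R^{e_i}$ with $\phi_i=A_i\Phi_i$. Let $u^\phi$ be obtained from $u$ by replacing each $u_i$ by $A_iu_i$. This map is smooth, and $|u^\phi|=1$ by \eqref{eq:positive}. By Lemma \ref{lem:stationary} and linearity, $-\Delta u^\phi=|du|^2u^\phi$. Taking the scalar product with $u^\phi$ gives $|du^\phi|=|du|$. So $u^\phi$ is harmonic.

By equivariance, $u_i=0$ where $y_i=0$. Therefore
\[
\widetilde u:=\Big(\big(|u_i|\,y_i/|y_i|\big)_i,\ (\alpha_j,\beta_j)_j\Big)
\]
is a continuous self-map of $\S^m$, and $u^\phi=J\circ\widetilde u$. Consider the homomorphism $t\mapsto(t^{p_j},t^{q_j})_j$ from $\S^1$ to $\prod_jT_j$. Through it the circle acts with weights $p_j,q_j$ in the domain and, by \eqref{eq:weights}, with weights $p_jq_j,k_j$ in the target. Lemma \ref{lem:degree} gives $\deg\widetilde u=k_1\cdots k_\ell$, which determines the class of $u^\phi$.

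Suppose that $\ell\ge1$, and let $x$ lie on the great circle $\{|z_1|=1\}$. Its stabilizer contains every $O(d_i)$, every $T_j$ with $j\ge2$, and the elements $(1,\omega)\in T_1$ with $\omega^{p_1}=1$. As $0<b_j<p_j$, all components of $u(x)$ other than $\alpha_1$ vanish. Hence $u$ wraps this circle $q_1$ times around a great circle, and $\max|du|\ge q_1$. If $\ell=0$, the circle $\{|y_{s'}|=1\}$ gives $\max|du|\geq g_{s'}$ in the same way.
\end{proof}

To prove smoothness we need one hypothesis on the slow blocks. For $\emptyset\ne I\subset\{1,\ldots,s\}$, set $D_I:=\sum_{i\in I}d_i$ and $G_I:=\prod_{i\in I}O(d_i)$. If $D_I\geq2$, let $\Lambda_I$ be the infimum of the mean value of $|dU|^2$ over all $G_I$-equivariant $H^1$ maps $U$ from $\S^{D_I-1}$ to the unit sphere of $\prod_{i\in I}\cH_i$. The hypothesis is
\begin{equation}\label{eq:U}
\Lambda_I>\frac{(D_I-2)^2}{4}\qquad\text{whenever }D_I\ge2.
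\end{equation}
For a single block it reads $4\lambda_i>(d_i-2)^2$, which is Smith's damping condition. Lemma \ref{lem:U} verifies it in the cases that we use.

\section{The competitive system}\label{sec:system}

Let $\cT$ consist of the indices $i=1,\ldots,s'$ and $(j,1),(j,2),(j,3)$, $j=1,\ldots,\ell$. To each of them we attach a potential:
\[
W_i:=\frac{\lambda_i}{|y_i|^2},\qquad W_{j,1}:=\frac{q_j^2}{|z_j|^2},\qquad W_{j,2}:=\frac{p_j^2}{|w_j|^2},\qquad W_{j,3}:=\frac{a_j^2}{|z_j|^2}+\frac{b_j^2}{|w_j|^2}.
\]
The \emph{radii of $\tau\in\cT$} are those that appear in the formula for $W_\tau$; the radius of $i$ is $|y_i|$ even if $\lambda_i=0$. An index is \emph{pure} if it has only one radius. Each radius $r$ belongs to exactly one pure index $\tau$, and $W_\tau\le CK^2/r^2$ for this index.

Let $X_\tau$ be the space of bounded functions $h\in H^1(\S^m)$ with $\int W_\tau h^2<\infty$. If $\tau=i$ and $d_i=1$, we also require $h$ to have zero trace on $\{y_i=0\}$. We let the components compete for a total density equal to one, and define
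\begin{equation}\label{eq:cK}
c_K:=\inf\Big\{\sum_{\tau\in\cT}\int\big(|\nabla f_\tau|^2+W_\tau f_\tau^2\big)\ :\ f_\tau\in X_\tau,\ \sum_{\tau\in\cT}f_\tau^2=1\text{ a.e.}\Big\}.
\end{equation}

\begin{lemma}\label{lem:minimizer}
We have $c_K\le CK^2$, and $c_K$ is attained by nonnegative functions $f_\tau$ that depend only on the radii.
\end{lemma}

\begin{proof}
For the bound, let $f_\tau$ be the radius of $\tau$ if $\tau$ is pure, and $0$ otherwise. A minimizer exists by Rellich's theorem and lower semicontinuity. Replace each $f_\tau$ by the square root of the average of $f_\tau^2$ over the group $\prod_iO(d_i)\times\T^{2\ell}$, where the torus $\T^{2\ell}$ rotates the coordinates $z_j,w_j$ independently. This preserves the constraints and the potential terms. By the Cauchy--Schwarz inequality it does not increase the Dirichlet integrals.
\end{proof}

We fix such a minimizer and set
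\[
V:=\sum_{\tau\in\cT}\big(|\nabla f_\tau|^2+W_\tau f_\tau^2\big),\qquad
Q_\tau(h):=\int\big(|\nabla h|^2+W_\tau h^2-Vh^2\big),\quad h\in X_\tau.
\]
The function $V\geq0$ depends only on the radii, and $\int V=c_K$. We use the same letter for a quadratic form and for its bilinear form.

\begin{lemma}\label{lem:Qtau}
For all $\tau\in\cT$ and $h\in X_\tau$ we have $Q_\tau(h)\ge0$ and $Q_\tau(f_\tau,h)=0$. In particular, the minimizer is a weak solution of the system
\begin{equation}\label{eq:system}
-\Delta f_\tau+W_\tau f_\tau=Vf_\tau,\quad\tau\in\cT,\qquad\sum_{\tau\in\cT} f_\tau^2=1,
\end{equation}
where the equation for $f_\tau$ holds on the set where the radii of $\tau$ are positive.
\end{lemma}

\begin{proof}
Let $\eps>0$. Append the entry $\sqrt\eps\,h$ to the vector $(f_\sigma)_{\sigma\in\cT}$, and divide the resulting vector $F$ by its length $(1+\eps h^2)^{1/2}$. Then replace the $\tau$-th entry and the appended one by their joint Euclidean norm, placed in position $\tau$. This gives a competitor in \eqref{eq:cK}. We have $|\nabla(F/|F|)|\le|\nabla F|/|F|$, and taking norms does not increase gradients. Therefore
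\[
\int V\le\int\frac{V+\eps(|\nabla h|^2+W_\tau h^2)}{1+\eps h^2},\qquad\text{that is,}\qquad
0\le\int\frac{|\nabla h|^2+W_\tau h^2-Vh^2}{1+\eps h^2}.
\]
Letting $\eps\to0$ we get $Q_\tau(h)\ge0$.

Since $\sum_\tau Q_\tau(f_\tau)=\int V-\int V=0$, each $Q_\tau(f_\tau)$ vanishes. The Cauchy--Schwarz inequality for the nonnegative form $Q_\tau$ then gives $Q_\tau(f_\tau,h)=0$.
\end{proof}

The choice of weights allows us to transfer this positivity to equivariant maps.

\begin{proposition}\label{prop:Q}
The form $Q(v):=\int(|dv|^2-V|v|^2)$ is nonnegative on $\cX$.
\end{proposition}

\begin{proof}
We treat each component of $v$ separately. By \eqref{eq:block}, the contribution of $v_i$ is $Q_i(|v_i|)\ge0$.

Let $h$ be $\alpha_j$ or $\beta_j$, and let $h=\sum_{\mathbf n}h_{\mathbf n}$ be its Fourier expansion under $\T^{2\ell}$, where $\mathbf n=(n_1,n_1',\ldots,n_\ell,n_\ell')\in\Z^{2\ell}$. Each $h_{\mathbf n}$ is a bounded $H^1$ function. The torus acts by isometries and preserves $V$, so Parseval's identity gives
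\[
\int\big(|dh|^2-V|h|^2\big)=\sum_{\mathbf n}\int\big(|dh_{\mathbf n}|^2-V|h_{\mathbf n}|^2\big).
\]
Separating the derivatives along the torus orbits from the remaining ones, we find
\begin{equation}\label{eq:mode}
|dh_{\mathbf n}|^2\ge|\nabla|h_{\mathbf n}||^2+\Big(\frac{n_j^2}{|z_j|^2}+\frac{(n_j')^2}{|w_j|^2}\Big)|h_{\mathbf n}|^2.
\end{equation}

The characters of $\S^1\times\S^1$ that are trivial on $T_j$ form the group $\Z(q_j,-p_j)$. Suppose that $h_{\mathbf n}\neq0$. If $h=\alpha_j$, equivariance gives
\[
(n_j,n_j')=(Nq_j,\,(1-N)p_j)\qquad\text{for some }N\in\Z.
\]
So the bracket in \eqref{eq:mode} is at least $W_{j,1}$ if $N\ge1$, and at least $W_{j,2}$ if $N\le0$. If $h=\beta_j$, then
\[
(n_j,n_j')=(a_j-Nq_j,\,Np_j-b_j)\qquad\text{for some }N\in\Z.
\]
As $q_j\ge2a_j$ and $p_j\ge2b_j$, the bracket is then at least $W_{j,3}$. In each case there is an index $\tau$ such that $|h_{\mathbf n}|\in X_\tau$ and the contribution of $h_{\mathbf n}$ is at least $Q_\tau(|h_{\mathbf n}|)\ge0$.
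\end{proof}

\section{Segregation and harmonic maps}\label{sec:segregation}

We first show that $f_{j,1}$ and $f_{j,2}$ are essentially confined to disjoint regions. In the proofs of the next two results we drop the index $j$, and write $f_1,f_2,f_3$ and $W_1,W_2,W_3$ for $f_{j,1},f_{j,2},f_{j,3}$ and their potentials. The same convention applies to the spaces $X_\tau$ and the forms $Q_\tau$.

\begin{lemma}\label{lem:segregation}
For every $j$,
\[
\int_{\{|z_j|\le2|w_j|\}}\frac{f_{j,1}^2}{|z_j|^2}+\int_{\{|w_j|\le2|z_j|\}}\frac{f_{j,2}^2}{|w_j|^2}\le C\,2^{-K/6}.
\]
\end{lemma}

\begin{proof}
Set $t:=|z|/|w|$. By \eqref{eq:weights}, $(q^2-a^2-9b^2)/K^2\to6$. So, for large $K$, on the set $\{t\le3\}$ we have
\begin{equation}\label{eq:gap}
W_1-W_3=\frac{q^2-a^2-b^2t^2}{|z|^2}\ge\frac{5K^2}{|z|^2},\qquad
|\nabla t|^2=\frac{t^2(1+t^2)}{|z|^2}\le\frac{90}{|z|^2}.
\end{equation}
Let $\chi=\chi(t)$ be a Lipschitz function of $t$ that vanishes for $t\ge3$. It belongs to $H^1(\S^m)$, because $|\nabla\chi|^2$ is bounded by a multiple of the integrable function $(|z|^2+|w|^2)^{-1}$. Hence $\chi f_1\in X_1\cap X_3$ and $\chi^2f_1\in X_1$. Lemma \ref{lem:Qtau} gives
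\[
\int|\nabla\chi|^2f_1^2=Q_1(\chi f_1)-Q_1(f_1,\chi^2f_1)=Q_3(\chi f_1)+\int(W_1-W_3)\chi^2f_1^2\ge\int(W_1-W_3)\chi^2f_1^2.
\]
Together with \eqref{eq:gap}, this yields
\[
K^2\int\chi(t)^2\frac{f_1^2}{|z|^2}\le18\int\chi'(t)^2\frac{f_1^2}{|z|^2}.
\]

Put $M(\sigma):=\int_{\{t\le\sigma\}}f_1^2/|z|^2$. For $2\le\sigma\le3-6/K$, take $\chi$ equal to $1$ for $t\le\sigma$, equal to $0$ for $t\ge\sigma+6/K$, and linear in between. We obtain $M(\sigma)\le\frac12M(\sigma+6/K)$. Iterating, $M(2)\le2^{-\lfloor K/6\rfloor}M(3)$, and $M(3)\le c_K/q^2\le C$. This bounds the first integral. For the second, interchange $(z,q,a)$ and $(w,p,b)$.
\end{proof}

Next we merge the two separated components, and compare the result with a least energy map.

\begin{proposition}\label{prop:density}
For large $K$, least energy maps exist. Each of them satisfies $0\le E(u)-c_K\le C2^{-K/6}$ and
\begin{equation}\label{eq:density}
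\Big|\int\chi\,\big(|du|^2-V\big)\Big|\le C\,2^{-K/12}\big(K+\|\nabla\chi\|_\infty\big)
\end{equation}
for every Lipschitz function $\chi:\S^m\to[0,1]$.
\end{proposition}

\begin{proof}
Let $\theta(t):=\frac\pi2\min\{1,(t-1)_+\}$. For each $j$ set $\theta_1:=\theta(|z|/|w|)$, $\theta_2:=\theta(|w|/|z|)$, and
\begin{align*}
\alpha&:=f_1\sin\theta_1\,\Big(\frac z{|z|}\Big)^{q}+f_2\sin\theta_2\,\Big(\frac w{|w|}\Big)^{p},\\
\beta&:=\big(f_3^2+f_1^2\cos^2\theta_1+f_2^2\cos^2\theta_2\big)^{1/2}\Big(\frac z{|z|}\Big)^{a}\Big(\frac w{|w|}\Big)^{-b}.
\end{align*}
These functions transform as in \eqref{eq:actions}, because $\zeta^q=\omega^p$ on $T_j$. The first summand of $\alpha$ vanishes where $|z|\le|w|$, and the second where $|w|\le|z|$. So $|\alpha|^2+|\beta|^2=f_1^2+f_2^2+f_3^2$.

By \eqref{eq:gap} and its counterpart for $W_2$, we have $W_3\le W_1$ where $\cos\theta_1\ne0$, and $W_3\le W_2$ where $\cos\theta_2\ne0$. Using the identity $|\nabla(f\sin\theta)|^2+|\nabla(f\cos\theta)|^2=|\nabla f|^2+f^2|\nabla\theta|^2$, we get
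\[
|d\alpha|^2+|d\beta|^2\le\sum_{\iota=1}^3\big(|\nabla f_\iota|^2+W_\iota f_\iota^2\big)+f_1^2|\nabla\theta_1|^2+f_2^2|\nabla\theta_2|^2.
\]
By \eqref{eq:gap} and Lemma \ref{lem:segregation}, the integral of the last two terms is at most $C2^{-K/6}$. The pairs $(\alpha,\beta)$, together with the components $f_i\Phi_i$ for the indices $i=1,\ldots,s'$ of $\cT$, therefore form a map $v\in\cX$ with $|v|=1$ and $E(v)\le c_K+C2^{-K/6}$. Hence least energy maps exist. If $u$ is one of them, then by Proposition \ref{prop:Q},
\[
0\le Q(u)=E(u)-c_K\le C2^{-K/6}.
\]

Since $|du|^2-V$ is $\Gamma$-invariant, in proving \eqref{eq:density} we may replace $\chi$ by its $\Gamma$-average. Then $\chi u\in\cX$. From $|u|=1$ we get
\[
Q(u,\chi u)=\int\chi\,(|du|^2-V),\qquad Q(\chi u)\le\int\big(|\nabla\chi|^2+\chi^2|du|^2\big)\le C\big(\|\nabla\chi\|_\infty^2+K^2\big).
\]
As $Q$ is nonnegative on $\cX$, we have $Q(u,\chi u)^2\le Q(u)\,Q(\chi u)$, and \eqref{eq:density} follows.
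\end{proof}

\begin{theorem}\label{thm:regularity}
Assume \eqref{eq:U}. If $K$ is large enough, then every least energy map is smooth.
\end{theorem}

\begin{proof}
Suppose that, for a sequence $K\to\infty$, some least energy map $u_K$ is not smooth in any neighborhood of a point $x_K$. We blow up the system \eqref{eq:system} at the scale $\rho:=K^{-2}$, passing to subsequences when needed.

\emph{Step 1: the blow-up.} We may assume that, for each radius $r$, the ratio $r(x_K)/\rho$ either is bounded or tends to infinity. Call $\tau\in\cT$ \emph{distant} if this ratio tends to infinity for all radii of $\tau$. Let $I$ be the set of indices $i\le s$ that are not distant, and let $D:=\sum_{i\in I}d_i$. There are points $x_K'\in\S^m$, at distance $O(\rho)$ from $x_K$, at which $y_i=0$ for all $i\in I$. Identify $T_{x_K'}\S^m$ isometrically with $\R^m=\R^D\times\R^{m-D}$, the first factor being $\prod_{i\in I}\R^{d_i}$, and set
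\[
\Psi_K(\xi):=\exp_{x_K'}(\rho\xi).
\]
This map commutes with $G_I$. The pullback of the round metric, divided by $\rho^2$, converges smoothly on compact sets to the Euclidean metric. We may write $x_K=\Psi_K(\xi_K)$ with $\xi_K\to\xi_0$. Let $\mu_K$ be the pullback of the measure $\rho^{2-m}V\,d\mathrm{vol}$.

Some radius is at least $c$ on a ball of fixed size around $x_K'$. If $\sigma$ is its pure index, then $\rho^2W_\sigma\le CK^{-2}$ on that ball. Apply the inequality $Q_\sigma\geq0$ to $h\circ\Psi_K^{-1}$, where $h\in C_c^\infty(\R^m)$. It shows that the measures $\mu_K$ are locally bounded, and that a weak limit $\mu$ satisfies
\begin{equation}\label{eq:hardy}
\int_{\R^m}h^2\,d\mu\le\int_{\R^m}|\nabla h|^2\qquad\text{for all }h\in C_c^\infty(\R^m).
\end{equation}
By the definition of $V$, the functions $F_{\tau,K}:=f_\tau\circ\Psi_K$ are bounded in $H^1_{\rm loc}$. So they converge weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ to functions $F_\tau\ge0$ with $\sum_\tau F_\tau^2=1$. Moreover, for every $R>0$,
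\begin{equation}\label{eq:potential}
\int_{B_R}\rho^2(W_\tau\circ\Psi_K)\,F_{\tau,K}^2\le C_R.
\end{equation}

\emph{Step 2: concentration at $\xi_0$.} Fix $r>0$. By Lemma \ref{lem:stationary} and Theorem \ref{thm:eps},
\[
\int_{B_{r\rho}(x_K)}|du_K|^2>\eps_0(r\rho)^{m-2}
\]
for large $K$, with $\eps_0$ independent of $K$. Apply \eqref{eq:density} with a function $\chi$ equal to $1$ on $B_{r\rho}(x_K)$, equal to $0$ outside $B_{2r\rho}(x_K)$, and with $|\nabla\chi|\le(r\rho)^{-1}$. The right-hand side is exponentially small, so it still tends to zero after multiplication by $\rho^{2-m}$. Hence
\begin{equation}\label{eq:concentration}
\mu\big(\overline{B_{3r}(\xi_0)}\big)\ge\eps_0r^{m-2}\qquad\text{for all }r>0.
\end{equation}

\emph{Step 3: $F_\tau=0$ if $\tau$ is distant.} Suppose not. Choose $R$ so that $B_R\supset B_2(\xi_0)$ and $F_\tau\not\equiv0$ in $B_R$. Since $\tau$ is distant, for large $K$ its radii are positive on $\Psi_K(B_{5R})$, and there the supremum of $W_\tau$ is at most twice its infimum. So \eqref{eq:potential} implies that $\rho^2W_\tau\circ\Psi_K\le C$ on $B_{5R}$.

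By \eqref{eq:system} and $V\geq0$, the function $F_{\tau,K}$ is a nonnegative weak supersolution of $-\Delta+C$ in $B_{5R}$ for the rescaled metric. The weak Harnack inequality \cite[Theorem 8.18]{GT} gives
\[
\operatorname*{ess\,inf}_{B_R}F_{\tau,K}\ge c\int_{B_{2R}}F_{\tau,K}\ge c_0>0
\]
for large $K$. Now test the rescaled equation \eqref{eq:system} with $0\le h\in C_c^\infty(B_R)$, use $c_0\le F_{\tau,K}\le1$, and let $K\to\infty$. We obtain
\[
c_0\int_{B_R}h\,d\mu\le\int_{B_R}\big(\nabla F_\tau\cdot\nabla h+Ch\big).
\]
Thus $F_\tau-C|\xi|^2/(2m)$ is a bounded superharmonic function in $B_R$ whose Riesz measure is at least $c_0\mu$. By the Riesz decomposition, the Newtonian potential of the restriction of $\mu$ to $B_1(\xi_0)$ is finite at $\xi_0$. However, by \eqref{eq:concentration},
\[
\int_{B_1(\xi_0)}|\xi-\xi_0|^{2-m}\,d\mu\ge(m-2)\int_0^1r^{1-m}\mu(B_r(\xi_0))\,dr=\infty.
\]
This contradiction proves the claim.

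\emph{Step 4: the remaining indices.} Suppose that $\tau$ is not distant and $\tau\notin I$. Then $W_\tau\ge cK^2/r^2$ for some radius $r$ with $r(x_K)=O(\rho)$. So $\rho^2W_\tau\circ\Psi_K\to\infty$ locally uniformly, and $F_\tau=0$ by \eqref{eq:potential}. In view of Step 3, it follows that $I\ne\emptyset$ and $\sum_{i\in I}F_i^2=1$.

The map $(f_i\Phi_i)_{i\in I}$ has energy density at most $V$. Hence its compositions with $\Psi_K$ converge weakly in $H^1_{\rm loc}$ to a $G_I$-equivariant map
\[
U:\R^D\times\R^{m-D}\to\prod_{i\in I}\cH_i\qquad\text{with}\qquad|U|=1,\quad|dU|^2\,d\xi\le\mu.
\]
If $D=1$, then $U$ is an $H^1_{\rm loc}$ function with values $\pm1$ that is odd in one variable. This is impossible.

If $D\ge2$, write $\xi=(y,\xi')\in\R^D\times\R^{m-D}$. For almost every $(r,\xi')$, the mean value of $|dU|^2$ over the sphere $\{|y|=r\}\times\{\xi'\}$ is at least $\Lambda_I/r^2$. So \eqref{eq:hardy} gives
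\[
\Lambda_I\int_{\R^m}\frac{h^2}{|y|^2}\le\int_{\R^m}|\nabla h|^2
\]
for every test function $h=h(|y|,\xi')$ supported in $\{y\ne0\}$. The best constant in this Hardy inequality is $(D-2)^2/4$, which contradicts \eqref{eq:U}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:degree} and \ref{thm:main}]
Let $n\ge3$ and $n+1=d+4\ell$ with $0\le d\le3$. If $d=0$, take $s=s'=0$. Otherwise take $s=s'=1$, with the slow block $(d,1)$ and $\phi_1=\Phi_1$ the identity. Then $m=n$, $\V=\R^{n+1}$, and $J$ is the identity. Condition \eqref{eq:U} holds by Lemma \ref{lem:U}.

For large $K$, least energy maps exist by Proposition \ref{prop:density}. They are smooth and harmonic by Theorem \ref{thm:regularity} and Lemma \ref{lem:stationary}. Let $u_K$ be one that satisfies \eqref{eq:positive}. By Proposition \ref{prop:class}, it has degree $k_1\cdots k_\ell=k$ and $\max|du_K|\ge K/2$. This proves Theorem \ref{thm:main}.

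Since $\max|du|$ is unchanged by isometries, Theorem \ref{thm:degree} follows for $n\ge3$. For $n=1,2$ one uses the maps $z\mapsto z^{|k|}$ and $z\mapsto\bar z^{|k|}$ of the circle and of the Riemann sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stems}]
Let $n\ge7$. The group $\pi_m(\S^n)$ is trivial if $m<n$ or $m-n\in\{4,5\}$. For $m-n=1,2,3$ it is cyclic of order $2$, $2$, $24$, and it is generated by the suspension of $\eta$, $\eta*\eta$, $\nu$, respectively \cite{To}. Here $*$ denotes the join, and $\eta:\S^3\to\S^2$ and $\nu:\S^7\to\S^4$ are the Hopf maps, which are quadratic eigenmaps. By Theorem \ref{thm:degree}, it suffices to represent $k$ times this generator for each $k\in\Z$.

Take, respectively, one slow block $(4,2)$ with the eigenmap $\eta$, two such blocks, or one block $(8,2)$ with the eigenmap $\nu$. Their target spaces have total dimension $e=3$, $6$ or $5$, so $n+1-e\ge2$. If $n+1-e$ is odd, add the slow block $(1,1)$ with the identity of $\S^0$. Condition \eqref{eq:U} holds by Lemma \ref{lem:U}.

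Let $\ell=0$ and $s'-s=\lfloor(n+1-e)/2\rfloor\ge1$. For $i>s$ use the eigenmaps $z\mapsto z^{K+\kappa_i}$ of $\S^1$, with $\kappa_{s+1}=k$ and all other $\kappa_i=1$. Then $[J]$ is $(K+k)(K+1)^{s'-s-1}$ times the generator, up to a sign that does not depend on $k$ or $K$. If $24$ divides $K$, this factor is congruent to $k$ modulo $24$. For large $K$ of this form, Proposition \ref{prop:density}, Theorem \ref{thm:regularity} and Proposition \ref{prop:class} give a harmonic map in $[J]$. As $k$ is arbitrary, every class is obtained.
\end{proof}

\appendix
\section{Two auxiliary lemmas}

The first lemma is a special case of the classical formula for the degree of a circle equivariant map.

\begin{lemma}\label{lem:degree}
Write $\R^{m+1}=Y\times(\C^2)^\ell$. Let $\S^1$ act trivially on $Y$. On the $j$-th copy of $\C^2$, let it act with weights $p_j,q_j>0$ in the domain and $p_jq_j,k_j$ in the target. If $\varphi:\S^m\to\S^m$ is continuous and equivariant, and $\langle\varphi(x),x\rangle\ge0$ for all $x\in\S^m\cap Y$, then $\deg\varphi=k_1\cdots k_\ell$.
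\end{lemma}

\begin{proof}
Extend $\varphi$ radially to a based equivariant map between the one-point compactifications of the two representations. We use reduced Borel cohomology with rational coefficients, and write $H^*(B\S^1)=\mathbb Q[X]$. Let $\Theta$ and $\Theta'$ be the Thom classes of the domain and the target. Each spans the cohomology in degree $m+1$, and becomes the orientation class when the action is forgotten. Hence
\begin{equation}\label{eq:thom}
\varphi^*\Theta'=(\deg\varphi)\,\Theta.
\end{equation}
Let $Y^+$ be the compactification of $Y$ and $\Theta_Y$ its orientation class. The restriction of a Thom class to $Y^+$ is $\Theta_Y$ times the Euler class of $(\C^2)^\ell$. So $\Theta$ restricts to $\big(\prod_jp_jq_j\big)X^{2\ell}\Theta_Y\ne0$, and $\Theta'$ restricts to $\big(\prod_jp_jq_jk_j\big)X^{2\ell}\Theta_Y$.

If no $k_j$ vanishes, then $Y^+$ is the fixed set on both sides, so $\varphi$ maps $Y^+$ to itself. There it is homotopic to the identity, because $\varphi(x)\ne-x$ on $\S^m\cap Y$. Restricting \eqref{eq:thom} to $Y^+$ gives the formula.

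If some $k_j$ vanishes, then $\varphi$ maps $Y^+$ into a fixed sphere of larger dimension, in which it is null-homotopic. So the left-hand side of \eqref{eq:thom} restricts to zero, and $\deg\varphi=0$.
\end{proof}

\begin{lemma}\label{lem:U}
Condition \eqref{eq:U} holds if there is a single slow block $(d,1)$ with $d\le3$. It also holds if the slow blocks form a sublist of $(4,2),(4,2),(1,1)$ or of $(8,2),(1,1)$.
\end{lemma}

\begin{proof}
Let $D:=D_I\geq2$, and let $U=(U_i)_{i\in I}$ be an equivariant $H^1$ map on $\S^{D-1}$ with $|U|=1$. On each $O(d_i)$-orbit the components of $U_i$ are spherical harmonics of degree $g_i$. So they are orthogonal on $\S^{D-1}$ to all polynomials of lower degree, and
\begin{equation}\label{eq:poincare}
\int_{\S^{D-1}}|dU_i|^2\ge g_i(g_i+D-2)\int_{\S^{D-1}}|U_i|^2.
\end{equation}
The possible values of $D$ are $2,3,4,5,8,9$. If $D\le5$, then \eqref{eq:poincare} gives $\Lambda_I\ge D-1>(D-2)^2/4$. If $D=8$, then all $g_i=2$ and $\Lambda_I\ge16>9$.

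Let $D=9$. Write the points of $\S^8$ as $(y,t)\in\R^8\times\R$, and write $U=(A,B)$, where $B$ is the component of the block $(1,1)$. The function $\psi:=t|y|^3$ is homogeneous of degree $4$, and its Euclidean Laplacian is $27\psi/|y|^2$. Therefore
\[
-\Delta_{\S^8}\psi=P\psi,\qquad P:=44-\frac{27}{|y|^2}\le17.
\]
The function $B$ is odd in $t$. Its restriction to the upper hemisphere is thus an $H^1$ limit of smooth functions with compact support in the set where $\psi>0$. For such a function $h$ we have $\int(|\nabla h|^2-Ph^2)=\int\psi^2|\nabla(h/\psi)|^2\ge0$. This form is continuous on $H^1$ by Hardy's inequality, so $\int_{\S^8}|\nabla B|^2\ge\int_{\S^8}PB^2$. By \eqref{eq:poincare},
\[
\int_{\S^8}|dA|^2\ge18\int_{\S^8}|A|^2\ge\int_{\S^8}P|A|^2.
\]
Since $|A|^2+B^2=1$, the mean value of $|dU|^2$ is at least that of $P$. The mean value of $|y|^{-2}$ on $\S^8$ is
\[
\int_0^{\pi/2}\cos^5\vartheta\,d\vartheta\Big/\int_0^{\pi/2}\cos^7\vartheta\,d\vartheta=\frac76.
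\]
Hence $\Lambda_I\ge44-\frac{63}2=\frac{50}4>\frac{49}4$.
\end{proof}

\end{document}
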